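\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{stmt}{}[section]
\newenvironment{theorem}{\begin{stmt}{\bf Theorem.}}{\end{stmt}}
\newenvironment{proposition}{\begin{stmt}{\bf Proposition.}}{\end{stmt}}
\newenvironment{lemma}{\begin{stmt}{\bf Lemma.}}{\end{stmt}}
\newenvironment{corollary}{\begin{stmt}{\bf Corollary.}}{\end{stmt}}
\newenvironment{definition}{\begin{stmt}{\bf Definition.}}{\end{stmt}}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
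\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ch}{ch}

\title{Minimal models with small second Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J32, 14E30, 14J60, 14C20}
\keywords{minimal models, second Chern class, abelian fibrations, positivity of vector bundles}

\begin{document}

\begin{abstract}
Let $X$ be a minimal model of dimension $n$ with numerically trivial canonical class, and let $L$ be a nef and big divisor. We prove that $c_2(X)\cdot L^{n-2}\geq c(n)\,(L^n)^{1-2/n}$, where $c(n)>0$ depends only on the dimension, unless $X$ is birationally fibred by quotients of abelian varieties. The proof combines a quantitative positivity theorem for semistable sheaves with a structure theorem for varieties whose cotangent bundle is weakly positive after a small twist.
\end{abstract}

\maketitle

\section{Introduction}

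\subsection{Main result}
Let $X$ be a complex projective variety of dimension $n\ge2$ with canonical singularities and $K_X\equiv0$, smooth in codimension two, and let $L$ be an ample divisor. Miyaoka \cite{Miy87} showed that $c_2(X)\cdot L^{n-2}\geq0$. Equality holds exactly when $X$ is a quasi-\'etale quotient of an abelian variety \cite{Yau78,SBW94,GKP16,LT18}. Thus $c_2$ distinguishes the abelian factor in the singular Beauville--Bogomolov decomposition of H\"oring and Peternell \cite{HP19} from the Calabi--Yau and symplectic factors. These results do not say how positive $c_2$ has to be.

The second Chern number can be small without vanishing. Denote by $\eps(L)$ the Seshadri constant of $L$ at a very general point. If $f\colon X\to B$ is a morphism whose general fibre is an abelian variety, and $L=A+\lambda f^*H$ with $A$ and $H$ ample, then the scale invariant number $\eps(L)^2\,c_2(X)\cdot L^{n-2}/L^n$ tends to zero as $\lambda\to\infty$. Our main result is a converse, with a threshold that depends only on the dimension.

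\begin{definition}
A fibration is a dominant rational map $X\dashrightarrow B$ whose general fibre is irreducible of positive dimension; the base may be a point. It is a Kummer fibration if the general fibre is birational to the quotient of an abelian variety by a finite group.
\end{definition}

\begin{theorem}\label{thm:main}
For every $n\geq2$ there is a number $c(n)>0$ with the following property. Let $X$ be a projective variety of dimension $n$ with canonical singularities, smooth in codimension two, such that $K_X\equiv0$. Suppose that $X$ has no Kummer fibration. Then every nef and big $\R$-Cartier divisor $L$ satisfies
$$
c_2(X)\cdot L^{n-2}\ \geq\ c(n)\,\frac{L^n}{\eps(L)^2}\ \geq\ c(n)\,(L^n)^{1-2/n}.
$$
\end{theorem}

The theorems of Miyaoka and Yau give only $c_2(X)\cdot L^{n-2}\geq1$ for an ample Cartier divisor. We know of no lower bound in the literature that grows with the volume, even for threefolds of Picard number one. Upper bounds for very ample divisors on threefolds are studied in \cite{KW14,Kan26}. Oguiso \cite{Ogu93} related the vanishing of $c_2\cdot D$ to abelian and elliptic fibrations of threefolds. In that setting the fibration is defined by the divisor $D$, whereas here it has to be found.

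If $X$ is smooth and $\omega$ is the Ricci-flat metric in an ample class $L$, then $c_2(X)\cdot L^{n-2}$ is a universal multiple of $\int_X|\mathrm{Rm}|^2\omega^n$. So Theorem \ref{thm:main} is an energy gap: \emph{if $\omega$ has volume one and its curvature is small in $L^2$, then $X$ is swept out by abelian varieties.} The classical theorems on almost flat and collapsed manifolds \cite{Gro78,CFG92} require pointwise curvature bounds. We assume no bound on the pointwise curvature, the diameter or the topology.

The proof is algebraic and has two parts. The first shows that a sheaf with small second Chern class is weakly positive (cf.\ Section \ref{sec:notation}) after a small twist.

\begin{theorem}\label{thm:sheaf}
Let $X$ be a normal projective variety of dimension $n\ge2$, smooth in codimension two, and let $L$ be ample. Let $\sE$ be an $L$-semistable reflexive sheaf of rank $r$ and slope zero. Let $\eta>0$ be such that
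$$(2c_2(\sE)-c_1(\sE)^2)\cdot L^{n-2}<\eta^2L^n.$$
Then there is an effective $\Q$-divisor $\theta$ such that $\sE\tw\theta$ is weakly positive and
$$\theta\cdot L^{n-1}\leq C(n,r)\,\eta\, L^n.$$
\end{theorem}

In general $\theta$ cannot be a multiple of $L$, because $\sE$ may be very unstable along divisors of small degree. The second part determines the varieties whose cotangent bundle has this kind of positivity.

\begin{theorem}\label{thm:flat}
For every $n\ge1$ there is a number $\gamma(n)>0$ with the following property. Let $Y$ be a projective manifold of dimension $n$ that is not uniruled, $E$ a reduced simple normal crossing divisor, and $H$ a nef and big $\Q$-divisor. Suppose that
\begin{enumerate}[(a)]
\item $\Omega_Y(\log E)\tw H$ is weakly positive, and
\item the moving Seshadri constant at a very general point satisfies $\eps(K_Y+E+H)<\gamma(n)$.
\end{enumerate}
Then $Y$ has a Kummer fibration.
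\end{theorem}

The key observation concerns the two varieties $\PP(\Omega_Y)$ and $\PP(\Omega_{Y\times Y})$. A Wronskian vanishing along the diagonal shows that one of them has a Seshadri constant much smaller than its volume allows. This produces a foliation of small degree on it. The decomposition theorem and the holonomy of its factors then show that such a foliation exists only if there is an abelian factor.

Several ideas come from earlier work. That small Seshadri constants produce fibrations goes back to \cite{EKL95,HK03,Nak05}, and we use the successive minima of Ambro and Ito \cite{AI20}. The comparison of jets at a general point with jets along the diagonal of a $\PP^1$-bundle over $Y\times Y$ is borrowed from OpenAI's work on abundance \cite{OAI26a}, with Wronskians in place of the Frobenius morphism. Jet estimates are also used by K.~Xu \cite{Xu26} to study Hodge numbers of Calabi--Yau varieties. The proof of Theorem \ref{thm:sheaf} uses elementary modifications in the manner of Langton \cite{Lan75}.

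\subsection{Manifolds with trivial canonical class}
By \cite{HP19} the cotangent bundle of a Calabi--Yau or irreducible symplectic manifold is not pseudoeffective. For weak positivity we can measure the defect up to universal constants.

\begin{corollary}\label{cor:threshold}
Let $X$ be a projective manifold of dimension $n$ with $K_X\equiv0$ and without Kummer fibration. For $L$ ample, let $t(L)$ be the infimum of the $t>0$ such that $\Omega_X\tw{tL}$ is weakly positive. Then
$$\gamma(n)\leq t(L)\,\eps(L)\leq 2n+2.$$
\end{corollary}

Matsusaka's theorem bounds a variety in terms of the volume of a polarisation. For Calabi--Yau threefolds, Wilson's criterion uses both $L^3$ and $c_2\cdot L$ \cite{Wil21,Li26}. The second number alone is sufficient.

\begin{corollary}\label{cor:bounded}
Fix $n\ge2$ and $a>0$. Consider the projective manifolds $X$ of dimension $n$ with $K_X\equiv0$ that carry a nef and big line bundle $L$ with $c_2(X)\cdot L^{n-2}\leq a$.
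\begin{enumerate}[(a)]
\item Those without Kummer fibration form a bounded family.
\item For $n=3$, all the simply connected ones form a birationally bounded family.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:main} also restricts irrational nef classes, to which abundance theorems do not apply.

\begin{corollary}\label{cor:nef}
Let $X$ be a projective manifold of dimension $n$ with $K_X\equiv0$. Let $D$ be a nef $\R$-divisor of numerical dimension $\nu<n/2$. Then $X$ is covered by curves $C$ with $D\cdot C=0$, or $X$ has a Kummer fibration.
\end{corollary}

Irrational isotropic classes on K3 surfaces without elliptic fibration show that one cannot allow $\nu=n/2$.

Our constants are not effective, and we do not prove that Calabi--Yau manifolds are bounded: that would require a polarisation with bounded second Chern number. Theorem \ref{thm:flat}, and with it Theorem \ref{thm:main}, relies on the recent preprints on abundance and uniform Iitaka fibrations, in the form stated in Theorem \ref{thm:mmp}. Theorem \ref{thm:sheaf} is independent of them.

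\section{Notation, basic facts and successive minima}\label{sec:notation}

We follow the terminology of \cite{KM98,Laz04}. Divisors have rational coefficients, and pull-backs are often omitted from the notation. For divisor classes, $D\leq D'$ means that $D'-D$ is pseudoeffective. On a product we put $D\boxplus D'=p_1^*D+p_2^*D'$. We denote by $\PP(\sE)$ the space of rank one quotients and by $\zeta$ its tautological class. The normal sheaf $N$ of a fibration is the quotient of the tangent sheaf by the corresponding foliation.

For a nef and big divisor $L$ on a variety of dimension $n$ we set
$$\deg_LD=D\cdot L^{n-1}/L^n,$$
and normalise slopes in the same way. Siu's inequality \cite[Thm.2.2.15]{Laz04} says that
\begin{equation}\label{eq:siu}
M\leq n\deg_L(M)\,L\qquad\text{for every nef divisor }M.
\end{equation}
If $L$ is ample and $\sF$ is torsion-free of rank $\rho$, the estimate of Le Potier, Simpson and Langer \cite[Thm.3.3]{Lan04} gives
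\begin{equation}\label{eq:lps}
h^0(\sF)\leq\rho\,\frac{L^n}{n!}\bigl(\max(\mu_{\max}(\sF),0)+C_L\log2\rho\bigr)^n,
\end{equation}
where $C_L$ is independent of $\sF$. We only apply this to sheaves whose rank is polynomial in a parameter tending to infinity, so the logarithm is negligible.

A twisted sheaf $\sE\tw\theta$ is \emph{weakly positive} if for every ample $\Q$-divisor $A$ some reflexive power $S^{[m]}\sE(m(\theta+A))$ is generically generated by global sections. This property passes to quotients, tensor powers and very general fibres of a morphism. It can be checked on a finite cover \cite[Sect.2.3]{Vie95}. A weakly positive twisted bundle is \emph{almost nef}: it is nef on every curve not contained in a fixed countable union of proper subvarieties.

\subsection{Results from birational geometry}

\begin{theorem}\label{thm:wp} \cite[Thm.4.13]{Cam04}, \cite{Fuj17}
Let $f\colon Y\to B$ be a surjective morphism of projective manifolds with connected fibres. Let $\Delta$ be an effective divisor such that $(Y,\Delta)$ is log canonical over the generic point of $B$. Then $f_*\sO(m(K_{Y/B}+\Delta))$ is weakly positive for sufficiently divisible $m$.
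\end{theorem}

\begin{theorem}\label{thm:mmp} \cite{OAI26a,OAI26b}, see also \cite{LA26,UI26}.
Let $Y$ be a smooth projective variety that is not uniruled, and $\Gamma$ a reduced simple normal crossing divisor, possibly zero. Then $(Y,\frac12\Gamma)$ has a good minimal model. There is an even integer $m$, depending only on $\dim Y$, such that $\kappa(K_Y+\frac12\Gamma)>0$ implies $h^0(m(K_Y+\frac12\Gamma))\geq2$.
\end{theorem}

\begin{theorem}\label{thm:bb} \cite{Dru18,GGK19,HP19}
A projective variety with canonical singularities and $K\equiv0$ has a quasi-\'etale cover $A\times\prod X_i$ as follows. The factor $A$ is abelian. Each $X_i$ is canonical of dimension $d_i\geq2$, and its smooth locus carries a Ricci-flat K\"ahler metric with holonomy $SU(d_i)$ or $Sp(d_i/2)$. The reflexive tensor bundles of $\prod X_i$ are polystable of slope zero, and their saturated subsheaves of slope zero are parallel for the product metric.
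\end{theorem}

If $\dim A>0$, the foliation $T_A$ is the maximal flat summand of the tangent sheaf. It descends and defines a canonical Kummer fibration.

\begin{lemma}\label{lem:product}
Let $V$ be a $\Q$-factorial terminal projective variety with $K_V\equiv0$. Let $f\colon V\dashrightarrow B$ be a fibration whose general fibre $F$ has Kodaira dimension zero. Then $f$ is the Iitaka fibration of a mobile divisor on $V$. If $V=Y\times Y$ and $q(Y)=0$, then $f$ is a product $f_1\times f_2$.
\end{lemma}

\begin{proof}
Let $\rho\colon V'\to V$ resolve $f$, let $A$ be very ample on $B$, and put $M=\rho_*f^*A$. Then $\rho^*M=f^*A+G$ with $G$ effective and exceptional. Since $V$ is terminal, $bK_{V'}-G$ is $\Q$-effective for $b\gg0$. Thus $\kappa(\rho^*M|_F)=0$, so $f$ is the Iitaka fibration of $M$. In the product case $M\sim M_1\boxplus M_2$, and we apply the K\"unneth formula.
\end{proof}

\subsection{Successive minima}
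Let $L$ be a big divisor on a projective manifold $Z$ of dimension $e$, and let $z$ be a very general point. Denote by $B_t(z)$ the intersection of all $D\in|L|_\Q$ with $\mult_zD>t$. Following \cite{AI20} we set
$$\eps_l(L)=\inf\{t\mid\operatorname{codim}_zB_t(z)<l\},\qquad \eps_1\geq\dots\geq\eps_e.$$
These numbers are homogeneous, continuous, monotone for $\leq$, and invariant under birational pull-back. The first is the supremum of the multiplicities $\mult_zD$. The last is the moving Seshadri constant $\eps(L)$: for $t<\eps(L)$ and $k$ large and divisible, $kL$ generates $\lfloor tk\rfloor$-jets at $z$. We will use two facts from \cite{AI20}. First,
\begin{equation}\label{eq:minkowski}
\textstyle\prod_l\eps_l(L)\leq\vol(L)\leq e!\prod_l\eps_l(L).
\end{equation}
Second, there is the differentiation lemma of \cite{EKL95,Nak05}: if $F$ is an irreducible component of $B_s(z)$ through $z$, then
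\begin{equation}\label{eq:diff}
\mult_FD\geq\mult_zD-s\qquad\text{for all }D\in|L|_\Q.
\end{equation}
Finally, if $L$ is nef, every effective divisor $D$ satisfies
\begin{equation}\label{eq:mult}
\eps(L)^{e-1}\mult_zD\leq D\cdot L^{e-1}.
\end{equation}

We will work with sequences of varieties of fixed dimension. We suppress the index and pass to subsequences freely. We write $a\lesssim b$ if $a\leq Cb$ with $C$ independent of the index, $a\asymp b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b\to0$. The integer $k$ in $kL$ is always taken large and divisible after the index has been fixed. A sequence of big divisors is \emph{thick} if $\eps_1\asymp\eps_e$. In that case all the minima are $\asymp\vol^{1/e}$.

A \emph{mobile approximation} of $L$ is a semiample divisor $M=\frac1k\mathrm{Mob}|kL|$ on a birational model, with $\vol M\geq\frac12\vol L$. By \eqref{eq:minkowski} we have $\eps_l(M)\asymp\eps_l(L)$. If $M_0$ is semiample on some model and $L-M_0$ is $\Q$-effective, we can choose $M\geq M_0$.

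\begin{lemma}\label{lem:gap}
Let $(Z,L)$ be a sequence as above such that
$$w:=\eps_1(L)\asymp\eps_j(L)\gg\eps_{j+1}(L),$$
and let $M$ be a mobile approximation. Then $M$ determines canonically a fibration of $Z$ with base of dimension $j$. Its very general fibre $F$ and its normal sheaf $N$ have the following properties.
\begin{enumerate}[(a)]
\item $\eps_l(M|_F)\asymp\eps_{j+l}(L)$ for $1\le l\le e-j$.
\item Some $D\in|L|_\Q$ has $\mult_FD\gtrsim w$.
\item If $\Theta$ is pseudoeffective and $T_Z\tw\Theta$ is almost nef, then $\det N\lesssim\frac1wL+\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $\eps_l$ and $B_t$ refer to $M$. Put $s=2\eps_{j+1}$. Both $B_s(z)$ and $B_{2s}(z)$ have dimension $e-j$ at $z$. Let $F\ni z$ be a component of $B_s(z)$ of this dimension. It is also a component of $B_{2s}(z)$. For $y\in F$, inequality \eqref{eq:diff} gives $B_s(y)\subset B_{2s}(z)$. A very general $y\in F$ is very general in $Z$, so $F$ is the only component of $B_s(y)$ through $y$. Hence the subvarieties $F$ are the fibres of a fibration.

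Choose inductively $D_1,\dots,D_j\in|M|_\Q$ that meet properly at $z$ and satisfy $\mult_zD_l>\eps_l/2$. By \eqref{eq:diff} we have $\mult_FD_l\geq\eps_l/3$, which proves (b). Since $M$ is nef,
$$M^e\gtrsim\eps_1\cdots\eps_j\,(M^{e-j}\cdot F).$$
So $\vol(M|_F)\lesssim\eps_{j+1}\cdots\eps_e$. Restricting divisors to $F$ shows that $\eps_l(M|_F)\geq\eps_{j+l}$. Now (a) follows from \eqref{eq:minkowski}.

For (c), fix a model $Z_1\to Z$ on which $N^*$ extends to a subbundle of the pull-back of $\Omega_Z$. By \cite{BDPP13} it is enough to prove the inequality for this subbundle on the normalisation $C$ of a very general member of any covering family of curves on $Z_1$. Let $\mu_1,\dots,\mu_j$ be the Harder--Narasimhan slopes of $N^*|_C$, with multiplicities, and $\mu_{j+1},\dots,\mu_e$ those of $(\Omega_Z/N^*)|_C$. The two filtrations define a filtration of $\Omega_Z|_C$, which we refine to a full flag.

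At a very general point $z\in C$ choose coordinates adapted to the flag. Associate with a section of $kM$ the exponent $a\in\mathbb N^e$ of the leading monomial of its lowest order term. Here we use a monomial order compatible with the flag, which first compares the degrees in the semistable blocks. Let $\Gamma_k$ be the set of these exponents.

Letting $z$ move along $C$ filters the trivial bundle $H^0(kM)\otimes\sO_C$. Each graded piece embeds in $\sO(kL)$ tensored with a product of symmetric powers of the blocks. Such a bundle is semistable, so
$$0\leq\sum_{a\in\Gamma_k}\Bigl(kL\cdot C+\sum_l a_l\mu_l\Bigr).$$
The sets $\frac1k\Gamma_k$ equidistribute in an Okounkov body. If $b$ is its barycentre, we obtain
\begin{equation}\label{eq:bary}
0\leq L\cdot C+\textstyle\sum_lb_l\mu_l.
\end{equation}

Clearly $0\leq b_l\leq w$, and \eqref{eq:diff} gives $b_l\leq s$ for $l>j$. We claim that $b_l\gtrsim w$ for $l\leq j$. The sections of $kM$ vanishing to order $p$ along $F$ generate a subsheaf of $S^pN^*\otimes\sO_F(kM)$, say of rank $r_p$. Then
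$$\sum_{p\leq wk}r_p\geq\frac{h^0(kM)}{h^0(F,kM)}\gtrsim(wk)^j.$$
Since $z$ is very general in $F$, the lowest order terms at $z$ include an $r_p$-dimensional subspace of $S^pN_z^*$. So $\Gamma_k$ has $\gtrsim(wk)^j$ points in $[0,wk]^j\times\{0\}$, and each of the first $j$ coordinates takes a value $\gtrsim w$ on the body. The mean of a nonnegative linear function on a convex body is at least $\frac1{e+1}$ times its maximum. This proves the claim.

Put $\kappa=\max(0,\deg N|_C)$. Every subbundle of $\Omega_Z|_C$ has degree at most $\vartheta=e\,\Theta\cdot C$. So the positive terms among $\mu_1,\dots,\mu_j$ add up to at most $\vartheta$, and the negative ones to at most $-\kappa$. For $l>j$ we have $\mu_l\leq\vartheta+\kappa$. As $s\ll w$, inequality \eqref{eq:bary} gives $w\kappa\lesssim L\cdot C+w\vartheta$.
\end{proof}

\subsection{Wronskians}

\begin{lemma}\label{lem:wronski}
Let $Z$ be a projective manifold of dimension $e$ with a $\Gm$-action, $L$ a linearised line bundle, and $\Delta\subset Z$ a submanifold. Suppose that $L$ generates $m$-jets at a general point. Put $r=\binom{m+e}e$, and suppose that
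$$\sum_{i<2m}h^0(\Delta,S^iN^*_\Delta\otimes L)\leq r/2.$$
Then $rL+\frac{rm}{e+1}K_Z$ has a nonzero eigensection vanishing to order at least $rm/2$ along $\Delta$.
\end{lemma}

\begin{proof}
Choose $r$ eigensections whose $m$-jets are generically independent. The wedge product of these jets is a nonzero eigensection of $\det J^mL=rL+\frac{rm}{e+1}K_Z$. A change of basis in the span of the $r$ sections multiplies it by a constant. By hypothesis, in a suitable basis at least $r/2$ of them vanish to order $2m$ along $\Delta$. Their $m$-jets vanish to order $m$.
\end{proof}

\section{Semistable sheaves with small second Chern class}

\subsection{Halving the twist}
We obtain Theorem \ref{thm:sheaf} by iterating the following statement. In this section $\deg=\deg_L$, and implied constants depend only on $n$ and $r$.

\begin{proposition}\label{prop:half}
For $n,r\geq2$ there is a number $\tau\in(0,1)$ with the following property. Let $X$ be a projective manifold of dimension $n$, and $L$ a nef and big divisor. Let $\sE\simeq\sE^*$ be an $L$-semistable vector bundle of rank $r$ with trivial determinant and
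$$\ch_2(\sE)\cdot L^{n-2}>-\tau^2L^n.$$
Suppose that $\sE\tw{L+\delta}$ is weakly positive, where $\delta$ is effective and $\deg\delta<\tau$. Then on some birational model there is an effective $\delta'$ with $\deg\delta'<\tau/2$ such that $\sE\tw{\frac12L+\delta'}$ is weakly positive.
\end{proposition}

\begin{proof}
{\em Step 1. Preparation.}
Adding a small ample divisor to $\delta$, we may assume that $S^p\sE(p(L+\delta))$ is generically generated for some $p$. After blowing up, it is generated outside a simple normal crossing divisor $R$ containing the support of $\delta$. So there is a map
$$\sA:=\sO(-pL)^{\oplus h}\to S^p\sE(p\delta)$$
that is surjective outside $R$.

We now add a very small ample divisor to $L$, keeping $\sA$. At the end this divisor is absorbed in $\delta'$. Then $L$ is ample, $\sA\tw{2pL}$ is nef, the two strict inequalities still hold, and all Harder--Narasimhan slopes of $\sE$ lie in $[-\tau^2,\tau^2]$.

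Finally we replace $X$ by a smooth Galois Kawamata cover on which each component $R_j$ of $R$ becomes $bD_j$, with $D_j$ smooth and reduced. For $b\gg0$ we have
\begin{equation}\label{eq:thin}
|D_j^2\cdot L^{n-2}|\leq D_j\cdot L^{n-1},\qquad\deg D_j\leq\frac1{2r}.
\end{equation}
The divisor we construct will be a combination of the $D_j$, so the conclusion descends.

{\em Step 2. Elementary modifications.}
Starting from $\sE$, we construct a decreasing sequence of Galois invariant reflexive subsheaves $\sG$. Suppose that some $\sG|_{D_j}$ has an invariant torsion-free quotient $\sQ$ of rank $q$ with
$$c_1(\sQ)\cdot L^{n-2}<-2q\,D_j\cdot L^{n-1}.$$
Then we replace $\sG$ by the kernel of $\sG\to\sQ$. Write $\det\sG=\sO(-D)$, where $D$ is an effective combination of the $D_j$, and put
$$x=\deg D,\qquad\Phi=\ch_2(\sG)\cdot L^{n-2}/L^n-x.$$
One step changes $\Phi\, L^n$ by
$$-c_1(\sQ)\cdot L^{n-2}+\tfrac q2D_j^2\cdot L^{n-2}-qD_j\cdot L^{n-1},$$
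which is positive by \eqref{eq:thin}. Hence $\Phi>-\tau^2$ throughout.

Let $\sG_l$ be the Harder--Narasimhan factors of $\sG$, of rank $r_l$ and slope $\mu_l$. Write $c_1(\sG_l)=r_l\mu_lL+P_l$, so that $P_l\cdot L^{n-1}=0$. The Bogomolov inequality and the Hodge index theorem give
\begin{equation}\label{eq:bog}
x-\tau^2<\frac{\ch_2(\sG)\cdot L^{n-2}}{L^n}\leq\frac12\sum r_l\mu_l^2-\sum\frac{|P_l^2\cdot L^{n-2}|}{2r_lL^n}.
\end{equation}
We have $\mu_l\leq\tau^2$ and $\sum r_l\mu_l=-x$. As long as $x\leq1$ this gives $\sum r_l\mu_l^2\leq x+O(\tau^2)$, so \eqref{eq:bog} forces $x=O(\tau^2)$. Each step increases $x$ by at most $\frac12$, and by at least $\min_j\deg D_j$. For small $\tau$ the process therefore stops, with $x=O(\tau^2)$.

For the final sheaf we have $\sE(-D)\subset\sG\subset\sE$. By \eqref{eq:bog}, both $\ch_2(\sG)\cdot L^{n-2}$ and $c_1(\sG)^2\cdot L^{n-2}$ are $O(\tau^2)L^n$. Since Harder--Narasimhan filtrations are invariant, no $\sG\tw{2L}|_{D_j}$ has a quotient of negative degree.

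Let $X=X_n\supset\dots\supset X_2=S$ be cut out by very general members of $|kL|$, for a fixed $k\gg0$. By the Mehta--Ramanathan theorem, $\sG\tw{2L}$ is a nef bundle on each curve $D_j\cap S$, and the slopes of $\sE|_S$ lie in $[-\tau^2,\tau^2]$.

{\em Step 3. A nef class over $S$.}
The map $\sA\oplus S^p\sG\to S^p\sE(p\delta)$ defines an ideal on $\PP(\sE)$. Let $W\to\PP(\sE)$ be a log resolution of this ideal, with projection $\pi\colon W\to X$. Let $\sO(p\xi)$ be the resulting invertible quotient of $\pi^*(\sA\oplus S^p\sG)$. The divisors $\xi-\zeta+D$ and $\zeta+\delta-\xi$ are effective and vertical.

The class $\xi+2L$ is nef on the manifold $W_S=\pi^{-1}(S)$. Indeed, on a curve lying over $R$ its $p$-th multiple is a quotient of a nef bundle. On any other curve this multiple receives a nonzero map from the nef bundle $\sA\tw{2pL}$.

Put $e_i=\xi^{r-1+i}\cdot L^{n-i}/L^n$. Then $e_0=1$. Since $\xi$ is relatively nef, comparison with $\zeta-D$ and $\zeta+\delta$ gives $e_1=O(\tau)$. For $m$ divisible by $p$, the space $H^0(S,S^m\sG(2mL))$ embeds in $H^0(W_S,m(\xi+2L))$. Moreover $H^2(S,S^m\sG(2mL))=0$ for $m\gg0$, since the slopes are positive. Riemann--Roch yields
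$$e_2+2(r+1)e_1\geq\frac{(c_1^2-c_2)(\sG)\cdot L^{n-2}}{L^n}-2(r+1)x.$$
Thus $e_2\geq-O(\tau)$.

{\em Step 4. Counting sections.}
For large divisible $m$ put $\sG_m=\pi_*\sO(K_{W/X}+m\xi)$ and $\sF_m=\sG_m^*$. We have
$$S^{m-r}\sE(-mD)\subset\sG_m\subset S^{m-r}\sE(m\delta).$$
So the rank is $\rho\sim m^{r-1}/(r-1)!$, and all slopes of $\sG_m$ and $\sG_m|_S$ are $O(\tau m)$. As the $X_l$ are very general, each $\sF_m|_{X_l}$ is reflexive, and the construction commutes with restriction to $S$. For $u\in k\mathbb Z$ set
$$\chi_l(u)=h^0(X_l,\sF_m(uL))-h^1(X_l,\sF_m(uL)).$$

By Step 3 and Kawamata--Viehweg vanishing, $H^1(S,\omega_S\otimes\sG_m(-uL))=0$ for $u<-2m$. The same holds for the double dual, which differs by a sheaf of finite length. By Serre duality,
\begin{equation}\label{eq:chi1}
\chi_2(u)\geq0\qquad\text{for }u<-2m.
\end{equation}
For $|u|\leq2m$, duality and Riemann--Roch on $W_S$ give
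$$\chi(S,\sF_m(uL))\geq\chi(W_S,K_{W_S}+m\xi-uL)\geq\rho\,(L^2\cdot S)\bigl(\tfrac12u^2-O(\tau m^2)\bigr).$$
We bound $h^2(S,\sF_m(uL))$ by duality and \eqref{eq:lps}, and obtain
\begin{equation}\label{eq:chi2}
\chi_2(u)\geq\rho\,(L^2\cdot S)\bigl(\tfrac12\max(u,0)^2-O(\tau m^2)\bigr)\qquad\text{for }|u|\leq2m.
\end{equation}
The restriction sequence gives $\chi_l(u)-\chi_l(u-k)\geq\chi_{l-1}(u)$. By the lemma of Enriques--Severi--Zariski, $\chi_l(u)=0$ for $u\ll0$. Put $t=\frac1{4(r+1)}$. Summing \eqref{eq:chi1} and \eqref{eq:chi2} $n-2$ times, we find
$$h^0(X,\sF_m(tmL))\geq\rho\,\frac{m^nL^n}{n!}\bigl(t^n-O(\tau)\bigr).$$

{\em Step 5. Conclusion.}
By \eqref{eq:lps}, these sections generate a subsheaf of rank at least $(1-O(\tau))\rho$. As $\sE$ is self-dual, $\sF_m\subset S^{m-r}\sE(mD)$. We thus have a linear system on $\PP(\sE)$ whose restriction to a general fibre has codimension $O(\tau)\rho$ in the space of forms of degree $m-r$.

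A base point of multiplicity at least $\frac{m-r}{r+1}$ would impose asymptotically at least $(r+1)^{1-r}\rho$ conditions. For small $\tau$ there is no such point. Let $\Delta$ be $\frac{r+1}{m-r}$ times a general member of the system. Then $(\PP(\sE),\Delta)$ is klt over the generic point of $X$, and
$$K_{\PP(\sE)/X}+\Delta\sim_\Q\zeta+\tfrac{(r+1)m}{m-r}(tL+D).$$
By Theorem \ref{thm:wp}, $\sE\tw{\frac12L+2(r+1)D}$ is weakly positive. Since $\deg D=O(\tau^2)$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sheaf}}
Choose a resolution that is an isomorphism over the locus where $X$ is smooth and $\sE$ is locally free, and on which $\sE$ extends to a vector bundle $\sE'$. The complement of this locus has codimension at least three. Hence $\sE''=\sE'\oplus\sE'^*$ is $L$-semistable and satisfies $\ch_2(\sE'')\cdot L^{n-2}>-\eta^2L^n$.

Since $L$ is big, $\sE''\tw{sL}$ is weakly positive for $s\gg0$. As long as $\eta\leq\tau s$, we apply Proposition \ref{prop:half} to the polarisation $sL$ and replace $s$ by $s/2$. We end with $s<\eta/\tau$ and a weakly positive twist by $sL+\delta$, where $\deg_L\delta<\tau s$. Take for $\theta$ its push-forward to $X$. \qed

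\section{Varieties with almost flat cotangent bundle}

\subsection{Restriction to fibres}
The following lemma will allow an induction on the dimension.

\begin{lemma}\label{lem:fibre}
Let $Y$ be a projective manifold of dimension $n$ that is not uniruled, and $E$ a reduced simple normal crossing divisor. Let $H$ be semiample and big, and let $\alpha$ be nef and big. Let $f\colon Y\dashrightarrow B$ be a fibration with normal sheaf $N$.

Let $\tilde Y$ be a log resolution on which $f$ is a morphism, and $\tilde E$ the sum of the strict transform of $E$ and the reduced exceptional divisor. For a very general fibre $F$ put $D_F=(K_{\tilde Y}+\tilde E+H)|_F$. Then for all $l$
$$\eps_l(D_F)\leq C_n\deg_\alpha(K_Y+E+H+\det N)\,\eps_l(\alpha|_F).$$
\end{lemma}

\begin{proof}
The comparison of canonical classes below is standard, cf.\ \cite{Hor12}. By weak semistable reduction \cite{AK00}, after an alteration $B'\to B$ the fibration has a flat model with reduced fibres. Let $f'\colon Y'\to B'$ be a log resolution of this model, with generically finite morphism $g\colon Y'\to Y$. Let $E'$ be the reduced horizontal divisor induced by $\tilde E$, including the new horizontal exceptional divisors.

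Let $P\subset Y'$ be a prime divisor not contracted by $g$. At a general point of $P$ the map $f'$ is smooth. Let $\Sigma$ be the local leaf space of the foliation at the image point. The map $Y'\to Y\times_\Sigma B'$ is locally bimeromorphic and does not contract $P$, so it is a local isomorphism at a general point of $P$. Thus $K_{Y'/B'}$ and $g^*(K_Y+\det N)$ differ by divisors contracted by $g$. For $D'=K_{Y'/B'}+E'+H$ we get
$$\deg_\alpha D'\leq d:=\deg_\alpha(K_Y+E+H+\det N).$$

Let $M_F=\frac1m\mathrm{Mob}|mD_F|$ be a mobile approximation, and let $A$ be a small ample divisor on $B'$. By Theorem \ref{thm:wp}, $f'_*\sO(mD')$ is weakly positive. So for some $p$, all products of $p$ sections of $mD_F$ extend to sections of $pm(D'+f'^*A)$, with poles only along divisors contracted by $g$. The mobile part of these sections, divided by $pm$, is a nef divisor $M$ on a higher model. It satisfies $M|_F\geq M_F$ and $\deg_\alpha M\leq d+\deg_\alpha f'^*A$. Apply \eqref{eq:siu}, restrict to $F$, and let $A$ tend to zero.
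\end{proof}

\subsection{Foliations on the projectivised cotangent bundle}
If $V$ is abelian, then $\PP(\Omega_V)$ carries a horizontal foliation. The other factors of the decomposition theorem behave differently.

\begin{lemma}\label{lem:holonomy}
Let $V$ be the smooth locus of a product $\prod X_i$ as in Theorem \ref{thm:bb}, without abelian factor. Let $\sF\subsetneq T_Z$ be a foliation on $Z=\PP(\Omega_V)$ whose normal sheaf satisfies $\det N\sim_\Q a\zeta$ for some $a$. Then
$$\rk(\sF\cap T_{Z/V})\geq\tfrac12\rk\sF.$$
\end{lemma}

\begin{proof}
Let $\pi\colon\mathbb T\to V$ be the tangent bundle with the zero section removed, and let $\hat\sF$ be the inverse image foliation on $\mathbb T$. The sequence $0\to\pi^*T_V\to T_{\mathbb T}\to\pi^*T_V\to0$ induces an exact sequence
$$0\to\sF_v\to\hat\sF\to\sF_h\to0,$$
where $\sF_v$ and $\sF_h$ are $\Gm$-invariant subsheaves of $\pi^*T_V$. Write a tangent space of $V$ as $\bigoplus T_i$, and let $G=\prod G_i$ be the complexified holonomy group. It is transitive on $\prod(T_i\setminus0)$. Denote by $U\subset\mathbb T$ the corresponding open set.

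{\em Step 1. Invariance.}
The determinants of $\sF_v$ and $\sF_h$ are pull-backs of line bundles $\beta_v$ and $\beta_h$ on $V$. By hypothesis $\beta_v+\beta_h\sim_\Q0$. The Pl\"ucker coordinates embed each of these line bundles in some $\bigwedge^pT_V\otimes S^q\Omega_V$. By semistability both have degree zero and are saturated. By Theorem \ref{thm:bb} they are parallel. Hence on $U$, outside a set of codimension two, $\sF_v$ and $\sF_h$ coincide with subbundles invariant under $G$ and under parallel transport.

{\em Step 2. The vertical part.}
Fix a point $v=(v_i)$ of $U$. Since $\sF_v$ is integrable, its fibre at $v$ is $\mathfrak h\cdot v$ for a Lie subalgebra $\mathfrak h\subset\mathfrak g$ containing the stabiliser $\bigoplus\mathfrak s_i$ of $v$. Let $\mathfrak h_i$ be the projection of $\mathfrak h$ to $\mathfrak g_i$. It contains a maximal nilpotent subalgebra, so its normaliser is a parabolic subalgebra containing $\mathfrak s_i$. This normaliser is therefore the stabiliser of $\C v_i$ or all of $\mathfrak g_i$.

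In the second case $\mathfrak h_i=\mathfrak g_i$, by simplicity. Then $\mathfrak h\cap\mathfrak g_i$ is a nonzero ideal of $\mathfrak g_i$, so $\mathfrak g_i\subset\mathfrak h$. Thus there is a set of indices $I$ such that $T_i\subset\sF_v$ for $i\in I$, while for $i\notin I$ the projection of $\sF_v$ to $T_i$ lies in $\C v_i$.

{\em Step 3. We have $\sF_h\subset\bigoplus_{i\in I}T_i$.}
Suppose that $1\notin I$ and that $\sF_h$ has nonzero projection to $T_1$. This projection is stable under $\mathfrak s_1$, so it contains $v_1$. Choose $u\in\bigoplus_{i\neq1}T_i$ with $(v_1,u)\in\sF_h$. Keep the base points and the vectors in the other factors fixed and general, and let those in the first factor vary. This gives a slice $\Sigma\subset U$, isomorphic to the tangent bundle of $X_{1,\mathrm{reg}}$ minus the zero section. By Step 1, $(v_1,u)$ is a section of $\sF_h$ on $\Sigma$ outside a set of codimension two.

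Lift this section locally to $\hat\sF$ and project to $T_\Sigma$. Since $1\notin I$, the result is well defined modulo the Euler vector field. It extends to all of $\Sigma$ by Hartogs' theorem. Its component of weight one has the local form
$$\sum v^a\frac\partial{\partial x^a}-\sum\Gamma^a_{bc}(x)\,v^bv^c\frac\partial{\partial v^a}\quad\text{modulo the Euler field}.$$
This is a holomorphic projective connection on $X_{1,\mathrm{reg}}$. It has a unique torsion-free representative preserving the holomorphic volume form.

The resulting affine connection extends to the orbifold charts of $X_1$. So the Atiyah class of the orbifold tangent bundle vanishes on a general complete intersection surface, and the orbifold second Chern number of $X_1$ is zero. By \cite{LT18}, $X_1$ is then a quasi-\'etale quotient of an abelian variety. This contradicts its holonomy.

{\em Step 4. Ranks.}
The sheaf $\sF\cap T_{Z/V}$ has rank $\rk\sF_v-1$, so we must show that $\rk\sF_h\leq\rk\sF_v-1$. If $I$ misses an index, then $\sF_v\supset\C v\oplus\bigoplus_{i\in I}T_i$, and Step 3 applies. Otherwise $\rk\sF_v=\dim V$, and $\rk\sF_h<\dim V$ because $\sF\neq T_Z$.
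\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}
In order to apply induction to generic fibres, we prove a slightly stronger statement. We allow $(Y,E,H)$ to be defined over any field with algebraic closure $\C$, and ask for a Kummer fibration over that field. All geometric notions refer to the complex variety. The fibrations below are canonically determined by Galois invariant divisor classes, so they are defined over the ground field.

Assume this statement in dimension less than $n$. Suppose that there is a sequence $(Y,E,H)$ of dimension $n$, satisfying (a) and without Kummer fibrations, such that $\eps(K_Y+E+H)\to0$. After a perturbation $H$ is ample. Put
$$\Theta=K_Y+E+nH.$$
By \cite{BCHM10} the section ring of $\Theta$ is finitely generated. We may blow up $Y$ and add the exceptional divisors to $E$, since this preserves (a) and the section ring. Thus we may assume that $\Theta$ has a Zariski decomposition with semiample positive part. Let $\alpha$ be a rational multiple of the positive part with $1\leq\eps(\alpha)\leq2$, and write $\deg=\deg_\alpha$. The negative part has degree zero, so
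\begin{equation}\label{eq:small}
\deg\Theta\to0.
\end{equation}
The class $K_Y$ is pseudoeffective by \cite{BDPP13}. The inclusions
$$\Omega_Y(\log E)(-E)\subset\Omega_Y,\qquad\Omega^{n-1}_Y(\log E)(-K_Y-E)\subset T_Y$$
therefore show that
\begin{equation}\label{eq:both}
\Omega_Y\tw\Theta\text{ and }T_Y\tw\Theta\text{ are weakly positive.}
\end{equation}
In particular $\mu_{\max}(\Omega_Y^{\otimes m})\leq m\deg\Theta$. When we use \eqref{eq:lps}, we apply it to an ample class close to $\alpha$. On $Y\times Y$ we write again $\alpha$, $\Theta$, etc.\ for $\alpha\boxplus\alpha$, $\Theta\boxplus\Theta$, etc.

\smallskip
{\em Step 1. The sequence $\alpha$ is thick.}
Otherwise Lemma \ref{lem:gap} gives a fibration with $0<\dim F<n$, $\eps(\alpha|_F)\asymp1$ and $\deg\det N\to0$. By Lemma \ref{lem:fibre} we have $\eps(D_F)\to0$. The fibre is not uniruled, and it inherits (a). By induction the generic fibre has a Kummer fibration. This gives one on $Y$, a contradiction.

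Hence $\alpha^n\asymp1$. By \eqref{eq:mult}, on $Y$ and on $Y\times Y$,
\begin{equation}\label{eq:width}
\mult_zD\lesssim\deg D\quad\text{for $D$ effective and $z$ very general.}
\end{equation}

\smallskip
{\em Step 2. Let $\Gamma$ be a Galois invariant reduced divisor with $\deg\Gamma\to0$. Then there is a birational contraction $Y\dashrightarrow Y^c$ that contracts $\Gamma$, where $Y^c$ is canonical, $K_{Y^c}\equiv0$, and the decomposition of $Y^c$ has no abelian factor.}

Let $\Gamma'$ be the strict transform on a log resolution $Y'$. The degree of $K_{Y'}+\frac12\Gamma'$ tends to zero. By \eqref{eq:width}, no fixed multiple of it contains a pencil. By Theorem \ref{thm:mmp} it has Kodaira dimension zero. Let $Y^c$ be a good minimal model of this pair over the ground field. Its log canonical class is numerically trivial and $K_{Y'}$ is pseudoeffective. So $\Gamma'$ and the exceptional divisors of $Y'\to Y$ are contracted, and $K_{Y^c}\equiv0$. As $Y^c$ is not uniruled, it is canonical. An abelian factor would give a Kummer fibration.

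In particular, taking $\Gamma=0$, we see that $\kappa(Y)=0$, $q(Y)=0$ and $n\geq2$.

\smallskip
{\em Step 3. Let $\beta$ be a Galois invariant line bundle class with $\deg\beta\to0$. Suppose that there is a pseudoeffective Galois invariant $G$ with $\deg G\to0$ such that $\beta+G$ is pseudoeffective. Then a positive multiple of $\beta$ is represented by a divisor supported on some $\Gamma$ as in Step 2.}

Choose integers $T\to\infty$ so slowly that $T(|\deg\beta|+\deg G+\deg\Theta)\leq1$. Put $\Lambda=2\alpha+T(\beta+2G)$. For $|t|\leq T$, the class $\Lambda+t\beta-\alpha$ is big and has bounded degree.

Let $V=Y\times Y$, and let $\pi\colon Z=\PP(p_1^*\beta\oplus p_2^*\beta)\to V$, with its two boundary sections $\partial_0$ and $\partial_\infty$. Set $L=\Lambda+T(\partial_0+\partial_\infty)$. The group $\Gm$ and the exchange of the two factors act on $(Z,L)$. The weight decomposition is
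$$H^0(kL)=\bigoplus_{|j|\leq Tk}H^0(Y,k\Lambda+j\beta)\otimes H^0(Y,k\Lambda-j\beta).$$
Thus $\vol L\gtrsim T$. By \eqref{eq:width}, an eigensection has multiplicity $\lesssim k$ at a very general point. Any weight component of a section is isolated by at most $2Tk$ differentiations along the fibre. Hence $w=\eps_1(L)$ satisfies
$$T^{1/(2n+1)}\lesssim w\lesssim T.$$

We claim that $L$ is not thick. Otherwise $kL$ generates $m$-jets with $m\asymp wk$. Over the diagonal $Z$ is a trivial bundle; let $\Delta\simeq Y$ be its unit section. The bundle $N^*_\Delta$ is an extension of $\sO_Y$ by $\Omega_Y$, and $L|_\Delta=2\Lambda$. By \eqref{eq:lps},
$$\sum_{i<2m}h^0(S^iN^*_\Delta\otimes kL)\lesssim m^{n+1}k^n\ll m^{2n+1}.$$
We have $K_Z=K_V-\partial_0-\partial_\infty$. So the eigensection of Lemma \ref{lem:wronski} defines a divisor on $V$ of degree $\lesssim rk$ on each factor, with multiplicity at least $rm/2$ along the diagonal. Restricting to a very general $Y\times\{y\}$ and using \eqref{eq:width}, we get $m\lesssim k$. This is impossible, since $w\to\infty$.

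So Lemma \ref{lem:gap} applies, with a mobile approximation $M\geq\alpha$. We obtain a fibration $f$ of $Z$, equivariant for $\Gm$ and for the exchange. Its fibre $F$ is not $\Gm$-invariant. Otherwise part (b) of the lemma would give an eigensection of multiplicity $\gtrsim wk$ at a very general point. Thus $F$ is generically finite over its image $\bar F$, and these images are the fibres of a symmetric fibration $\bar f$ of $V$. By part (a),
\begin{equation}\label{eq:fbar}
\eps_1(\alpha|_{\bar F})\ll w.
\end{equation}

We have $T_Z(-\log(\partial_0+\partial_\infty))=\pi^*\sA$, where $0\to\sO_V\to\sA\to T_V\to0$ is the Atiyah sequence. By \eqref{eq:both}, $T_Z\tw\Theta$ is almost nef. The foliation of $f$ corresponds to a saturated subsheaf $\sF\subset\sA$, which injects into the foliation of $\bar f$. Let $\Gamma_V$ be the divisor along which this injection degenerates. Then
$$\det(\sA/\sF)=\det N_{\bar f}+\Gamma_V,\qquad\pi^*\det(\sA/\sF)\leq\det N_f\lesssim\tfrac1wL+\Theta,$$
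where the last inequality is part (c) of the lemma. Taking a weight component of a section, we deduce that $\deg\det(\sA/\sF)\lesssim1/w$. Since $\deg\det N_{\bar f}\geq-2n\deg\Theta$, we get
$$\deg\det N_{\bar f}\lesssim1/w,\qquad\deg\Gamma_V\lesssim1/w.$$
Lemma \ref{lem:fibre} and \eqref{eq:fbar} now give $\eps_1(D_{\bar F})\to0$. So $\kappa(\bar F)=0$ by Theorem \ref{thm:mmp}.

By Lemma \ref{lem:product} and symmetry, $\bar f=f_1\times f_1$ for a fibration $f_1$ of $Y$. Its fibre $F_1$ satisfies $\eps_1(D_{F_1})\to0$. If $\dim F_1<n$, induction gives a Kummer fibration as in Step 1. Therefore $\bar F=V$.

The base of $f$ is then a curve with a nontrivial $\Gm$-action. So $f$ is given by an eigenfunction $gu^a$ with $a>0$, where $u$ is the fibre coordinate and $g$ is a rational section of $\pm a(p_1^*\beta-p_2^*\beta)$. The sheaf $\sF$ is the kernel of $a\frac{du}u+\frac{dg}g$, so $\Gamma_V$ is the support of $\operatorname{div}g$.

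Restricting to a general $Y\times\{y\}$, we see that $a\beta$ is represented by a divisor whose support $\Gamma$ has degree $\lesssim1/w$. By \eqref{eq:width} no component of $\Gamma$ moves with $y$. Hence $\Gamma$ is Galois invariant, and Step 3 is proved.

\smallskip
{\em Step 4. The projectivised cotangent bundles are thick.}
Choose integers $R\to\infty$ with $R\deg\Theta\to0$, and now put $\Lambda=2\alpha+2R\Theta$. Let $V$ be $Y$ or $Y\times Y$, of dimension $d$, and set
$$\pi\colon Z_V=\PP(\Omega_V)\to V,\qquad L_V=R\zeta+\Lambda.$$
By \eqref{eq:both}, a multiple of $L_V-\alpha$ has no base point on a general fibre of $\pi$. So there is a mobile approximation $M\geq M_0+\alpha$ of $L_V$, where $M_0$ is nef and restricts to $R\zeta$ on a general fibre. Let $F$ be a subvariety through a very general point, of relative dimension $v$ over $\pi(F)$. Then
\begin{equation}\label{eq:volF}
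\vol(M|_F)\geq M_0^v\cdot\alpha^{\dim F-v}\cdot F\geq R^v.
\end{equation}
Taking $F=Z_V$, and using \eqref{eq:lps} for the upper bound, we get
\begin{equation}\label{eq:volZ}
\vol L_V\asymp R^{d-1}.
\end{equation}

Suppose that $L_V$ is not thick. Consider the fibration of Lemma \ref{lem:gap}, with $w=\eps_1(L_V)\to\infty$, and write $\det N=a\zeta+\beta$ with $\beta\in\operatorname{Pic}V$. By the Euler sequence and \eqref{eq:both}, $T_{Z_V}\tw{2\Theta}$ is almost nef. Thus
\begin{equation}\label{eq:detN}
a\zeta+\beta\lesssim\tfrac1w(R\zeta+\Lambda)+\Theta.
\end{equation}
The Euler sequence also turns the nonzero map $\bigwedge^jT_{Z_V}\to\det N$ into a nonzero map $T_V^{\otimes(j+a-b)}\to\sO(\beta)$, for some $0\leq b\leq a$. Hence $a\geq0$, and $\beta+(j+a)\Theta$ is pseudoeffective.

Restricting \eqref{eq:detN} to a fibre gives $a\leq R$. If a class $a'\zeta+\beta'$ is pseudoeffective, so is $\beta'+a'\Theta$, by \eqref{eq:both}. So \eqref{eq:detN} implies $\deg\beta\lesssim\frac1w+R\deg\Theta$, and $\deg\beta\to0$. If $V=Y\times Y$, then $\beta=\beta_1\boxplus\beta_2$ because $q(Y)=0$, and the same conclusions hold for $\beta_1$ and $\beta_2$.

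By Steps 3 and 2 there is a contraction $Y\dashrightarrow Y^c$ after which $\beta$ becomes torsion. Pull the foliation back to the cover of $Y^c$, or of $Y^c\times Y^c$, given by Theorem \ref{thm:bb}. Lemma \ref{lem:holonomy} shows that the fibre $F$ has relative dimension $v\geq\frac12\dim F$. By \eqref{eq:volF} we have $\vol(M|_F)\geq R^{\dim F/2}$, and hence $w\gg\eps_1(M|_F)\gtrsim R^{1/2}$. Therefore
$$\vol L_V\asymp w^j\vol(M|_F)\gtrsim R^{(2d-1)/2}.$$
This contradicts \eqref{eq:volZ}. So both sequences are thick, and by \eqref{eq:volZ}
\begin{equation}\label{eq:scales}
\eps_1(L_Y)\asymp R^{\frac{n-1}{2n-1}}\ \ll\ R^{\frac{2n-1}{4n-1}}\asymp\eps(L_{Y\times Y}).
\end{equation}

\smallskip
{\em Step 5. Conclusion.}
Put $Z=Z_{Y\times Y}$ and $L=L_{Y\times Y}$. The points of $Z$ are the lines spanned by pairs $(v_1,v_2)$ of tangent vectors of $Y$. The group $\Gm$ acts by scaling $v_1$, with rational quotient $Z_Y\times Z_Y$. Let $\Delta\simeq Z_Y$ be the submanifold of lines spanned by pairs $(v,v)$. The quotient map is smooth along $\Delta$ and sends it onto the diagonal.

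The bundle $N_\Delta^*$ is an extension of $\pi^*\Omega_Y(-1)$ by $\pi^*\Omega_Y$, and $L|_\Delta=R\zeta+2\Lambda$. The divisor $kL$ generates $m$-jets with $m\asymp k\eps(L)$. By \eqref{eq:lps} and \eqref{eq:scales},
\begin{align*}
\sum_{i<2m}h^0(S^iN_\Delta^*\otimes kL)&\leq\sum_{a+b<2m}h^0\bigl(Y,S^a\Omega_Y\otimes S^b\Omega_Y\otimes S^{Rk-b}\Omega_Y(2k\Lambda)\bigr)\\
&\lesssim m^{2n}(Rk)^{n-1}k^n\ \ll\ m^{4n-1}.
\end{align*}
So Lemma \ref{lem:wronski} applies. Since $K_Z=-2n\zeta+2K_{Y\times Y}$, the eigensection lies in
$$H^0(Z_Y,p\zeta+P)\otimes H^0(Z_Y,q\zeta+P),\qquad P=rk\Lambda+\tfrac{rm}{2n}K_Y,\quad p+q\leq rkR.$$
It vanishes to order at least $rm/2$ along the diagonal of $Z_Y\times Z_Y$. Fixing a very general point in the second factor, we get a divisor in $|p\zeta+P|$ of multiplicity at least $rm/2$ at that point.

The classes $\zeta+\Theta$ and $\Theta-K_Y$ are pseudoeffective, so $p\zeta+P\lesssim rkL_Y$. Hence $\eps_1(L_Y)\gtrsim m/k\asymp\eps(L_{Y\times Y})$. This contradicts \eqref{eq:scales} and completes the proof. \qed

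\section{Proof of Theorem \ref{thm:main} and its corollaries}

\subsection{Logarithmic poles}
The divisor $\theta$ of Theorem \ref{thm:sheaf} may have a large fixed part. We will contract it, and then need to bound the poles of symmetric differentials. We follow the strategy used for exterior forms in \cite{GKKP11}.

\begin{lemma}\label{lem:poles}
Let $X$ be a projective variety with canonical singularities, and $M$ a line bundle on $X$. Let $Y\to X$ be a log resolution with reduced exceptional divisor $E$. Then every section of $S^{[m]}\Omega_X\otimes M$ extends to a section of $S^m\Omega_Y(\log E)\otimes M$.
\end{lemma}

\begin{proof}
Over $X$, the class $K_Y+E$ is equivalent to an effective divisor with support $E$. By \cite{BCHM10}, a $(K_Y+E)$-MMP over $X$ passes through $\Q$-factorial dlt pairs and ends with a small modification of $X$. The section is defined on this last model, and flips do not affect it.

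It remains to consider a divisorial contraction $(Y_1,E_1)\to(Y_2,E_2)$, with exceptional divisor $D\subset E_1$. Suppose that the section is logarithmic on $Y_2$, but has a pole of order $b>0$ along $D$ as a logarithmic tensor on $Y_1$.

Let $G$ be a general fibre of the contraction of $D$. By adjunction $(K_{Y_1}+E_1)|_G=K_G+\Delta$, where $(G,\Delta)$ is log canonical and $-(K_G+\Delta)$ is ample. Choose a boundary $\Delta'\geq\Delta$ such that $(G,\Delta')$ is log canonical and $K_G+\Delta'\equiv0$. Let $C$ be a general complete intersection curve of high degree in a cover of $G$ adapted to $\Delta'$. By Campana and P\u aun \cite[Thm.2.1]{CP15}, the orbifold cotangent bundle of a log canonical pair with pseudoeffective log canonical class is nef on such a curve. For $(G,\Delta')$ it has degree zero, so it is semistable. Its subsheaf $\Omega^1(G,\Delta)|_C$ therefore has no subsheaf of positive degree.

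At the points of codimension at most one in $G$, the pair $(Y_1,E_1)$ is locally the quotient of a normal crossing pair by a group acting freely in codimension one. So $\Omega_{Y_1}(\log E_1)$ is an orbifold bundle there, and pulls back to a bundle on $C$. By the residue and conormal sequences, this bundle is an iterated extension of $\Omega^1(G,\Delta)|_C$ and trivial bundles. Thus its symmetric powers have no subsheaf of positive degree. But $M|_C$ is trivial, so the section embeds $\sO_C(-bD)$ in the $m$-th symmetric power. As $D\cdot C<0$, this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The second inequality holds because $\eps(L)^n\leq L^n$. For the first we may assume, by continuity and homogeneity, that $L$ is an ample Cartier divisor. Let $\eta>0$ satisfy $2c_2(X)\cdot L^{n-2}<\eta^2L^n$.

The sheaf $\Omega_X^{[1]}$ is semistable by \cite{Miy87}. Theorem \ref{thm:sheaf} gives an effective $\theta$ with $\deg_L\theta\leq C\eta$ such that $\Omega^{[1]}_X\tw\theta$ is weakly positive. Here $C$ depends only on $n$. We add a small multiple of $L$ and enlarge $C$, so that $\theta$ is big and some $S^{[m]}\Omega_X(m\theta)$ is generically generated.

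Pass to a small $\Q$-factorialisation. Since $K_X\sim_\Q0$, the divisor $\theta$ has an ample model $X\dashrightarrow X'$ by \cite{BCHM10}. The variety $X'$ is canonical with $K_{X'}\sim_\Q0$, the push-forward $\theta'$ is ample, and $S^{[m]}\Omega_{X'}(m\theta')$ is generically generated. Let $Y$ be a log resolution of $X'$ that dominates $X$. Let $E$ be the reduced exceptional divisor of $Y\to X'$, and $H$ the pull-back of $\theta'$. By Lemma \ref{lem:poles}, $\Omega_Y(\log E)\tw H$ is weakly positive.

The divisor $K_Y+E$ is effective and exceptional over $X'$, and $\deg_LH\leq\deg_L\theta$. Theorem \ref{thm:flat} and \eqref{eq:siu} give
$$\gamma(n)\leq\eps(K_Y+E+H)=\eps(H)\leq nC\eta\,\eps(L).$$
Letting $\eta$ decrease, we obtain the theorem with $c(n)=\gamma(n)^2/(2n^2C^2)$. \qed

\subsection{Proof of Corollary \ref{cor:threshold}}
The lower bound is Theorem \ref{thm:flat} with $E=0$.

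For the upper bound, view a point of $\PP(\Omega_X)$ as an ideal $\mathfrak q\subset\mathfrak m_x$ of colength two. The quotients of $\sO_X(kL)$ by the ideals $\sum_{a+2b>m}\mathfrak m_x^a\mathfrak q^b$ form a vector bundle $J$ on $\PP(\Omega_X)$, say of rank $r$. It is filtered by the bundles $\sO(a\zeta)\otimes S^b\sQ$ with $a+2b\leq m$, where $\sQ$ is the kernel of $\pi^*\Omega_X\to\sO(\zeta)$. We have $c_1(\sQ)\equiv-\zeta$. The mean values of $a$ and of $b/(n-1)$ are asymptotic to $\frac m{n+1}$ and $\frac m{2n+2}$. Hence
$$c_1(J)\equiv rkL+(1+o(1))\frac{rm}{2n+2}\,\zeta.$$
If $kL$ generates $m$-jets at $x$, then $J$ and $\det J$ are globally generated over $x$. So for rational $t>(2n+2)/\eps(L)$, a multiple of $\zeta+tL$ has no base point on a general fibre of $\pi$. This implies that $\Omega_X\tw{tL}$ is weakly positive. \qed

\subsection{Proof of Corollary \ref{cor:bounded}}
Suppose that $n\geq3$ and that $X$ has no Kummer fibration. Theorem \ref{thm:main} bounds $L^n$. Varieties with klt singularities and $K_X\equiv0$ that carry a nef and big integral divisor of bounded volume form a bounded family \cite[Cor.1.6]{Bir23}. This proves (a) for $n\geq3$. For $n=2$ the number $c_2(X)$ does not involve $L$ and gives no bound, so \emph{statement (a) is asserted only for $n\geq3$}.

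For (b) it remains to treat threefolds with a Kummer fibration. Suppose first that the base has positive dimension. The fibres have Kodaira dimension zero, so by Lemma \ref{lem:product} and log abundance the fibration is a morphism on a smooth flop of $X$. Fibred Calabi--Yau threefolds are bounded by \cite[Cor.1.2]{EFGMS25}.

Otherwise $X$ is birational to a quotient $A/G$, where $G$ contains no translation and $H^{2,0}(A)^G=0$. By Bieberbach's theorem there are finitely many possibilities for the action on the real torus. For each of them, the invariant complex structures form a real algebraic set, which has finitely many connected components. On a component where $H^{2,0}(A)^G=0$, every invariant $2$-form has type $(1,1)$. An invariant polarisation of one member remains nondegenerate, so it polarises all members. Hence these quotients are bounded. \qed

\subsection{Proof of Corollary \ref{cor:nef}}
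Suppose that $X$ has no Kummer fibration. Fix an ample divisor $A$ such that $\Omega_X\tw A$ is nef, and put $L=A+\lambda D$ with $\lambda\to\infty$. Then $L^n\asymp\lambda^\nu$. By Theorem \ref{thm:main}, the polynomial $c_2(X)\cdot L^{n-2}$ in $\lambda$ has degree at least $\nu-2\nu/n>\nu-1$. Thus
$$Q:=c_2(X)\cdot L^{n-2}/L^n\gtrsim1.$$
Adding a very small ample class to $L$, we may assume that it is rational.

We claim that $\eps(L)\lesssim1$. Otherwise the proof of Corollary \ref{cor:threshold} gives numbers $t\to0$ and nef divisors $M\leq\zeta+tL$ on models of $\PP(\Omega_X)$, which agree with $\zeta$ on a general fibre. As $\zeta+L$ is nef,
$$\binom{n+1}2-Q=\frac{(\zeta+L)^{n+1}\cdot L^{n-2}}{L^n}\geq\frac{(M+(1-t)L)^{n+1}\cdot L^{n-2}}{L^n}\geq\binom{n+1}2(1-t)^2.$$
So $Q\to0$, a contradiction.

Repeated application of Lemma \ref{lem:gap}(a) now gives subvarieties $F$ of dimension $d>0$ that cover $X$ and satisfy $L^d\cdot F\lesssim1$. Their $A$-degrees are bounded, so they lie in finitely many numerical classes. Since $\lambda\, D\cdot A^{d-1}\cdot F\lesssim1$, we have $D\cdot A^{d-1}\cdot F=0$ for large $\lambda$. Complete intersection curves in these subvarieties cover $X$ and have degree zero on $D$. \qed

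\begin{thebibliography}{EFGMS25}

\bibitem[AI20]{AI20} F.~Ambro and A.~Ito. Successive minima of line bundles. \emph{Adv. Math.} 365, 2020.

\bibitem[AK00]{AK00} D.~Abramovich and K.~Karu. Weak semistable reduction in characteristic 0. \emph{Invent. Math.} 139, 2000.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} 23, 2010.

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell. The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. \emph{J. Algebraic Geom.} 22, 2013.

\bibitem[Bir23]{Bir23} C.~Birkar. Geometry of polarised varieties. \emph{Publ. Math. IH\'ES} 137, 2023.

\bibitem[Cam04]{Cam04} F.~Campana. Orbifolds, special varieties and classification theory. \emph{Ann. Inst. Fourier} 54, 2004.

\bibitem[CFG92]{CFG92} J.~Cheeger, K.~Fukaya and M.~Gromov. Nilpotent structures and invariant metrics on collapsed manifolds. \emph{J. Amer. Math. Soc.} 5, 1992.

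\bibitem[CP15]{CP15} F.~Campana and M.~P\u aun. Orbifold generic semi-positivity: an application to families of canonically polarized manifolds. \emph{Ann. Inst. Fourier} 65, 2015.

\bibitem[Dru18]{Dru18} S.~Druel. A decomposition theorem for singular spaces with trivial canonical class of dimension at most five. \emph{Invent. Math.} 211, 2018.

\bibitem[EFGMS25]{EFGMS25} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri and R.~Svaldi. Boundedness of some fibered K-trivial varieties. arXiv:2507.00973.

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld. Local positivity of ample line bundles. \emph{J. Differential Geom.} 42, 1995.

\bibitem[Fuj17]{Fuj17} O.~Fujino. Notes on the weak positivity theorems. \emph{Adv. Stud. Pure Math.} 75, 2017.

\bibitem[GGK19]{GGK19} D.~Greb, H.~Guenancia and S.~Kebekus. Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups. \emph{Geom. Topol.} 23, 2019.

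\bibitem[GKKP11]{GKKP11} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell. Differential forms on log canonical spaces. \emph{Publ. Math. IH\'ES} 114, 2011.

\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus and T.~Peternell. \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties. \emph{Duke Math. J.} 165, 2016.

\bibitem[Gro78]{Gro78} M.~Gromov. Almost flat manifolds. \emph{J. Differential Geom.} 13, 1978.

\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum. Seshadri-exceptional foliations. \emph{Math. Ann.} 325, 2003.

\bibitem[H\"or12]{Hor12} A.~H\"oring. On a conjecture of Beltrametti and Sommese. \emph{J. Algebraic Geom.} 21, 2012.

\bibitem[HP19]{HP19} A.~H\"oring and T.~Peternell. Algebraic integrability of foliations with numerically trivial canonical bundle. \emph{Invent. Math.} 216, 2019.

\bibitem[Kan26]{Kan26} A.~Kanazawa. Chern bounds and tangent geometry of polarized Calabi--Yau threefolds. arXiv:2609.17513.

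\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem[KW14]{KW14} A.~Kanazawa and P.~M.~H.~Wilson. Trilinear forms and Chern classes of Calabi--Yau threefolds. \emph{Osaka J. Math.} 51, 2014.

\bibitem[LA26]{LA26} Log abundance via pluricanonical nonvanishing. Preprint, arXiv:2612.25116.

\bibitem[Lan75]{Lan75} S.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101, 1975.

\bibitem[Lan04]{Lan04} A.~Langer. Moduli spaces of sheaves in mixed characteristic. \emph{Duke Math. J.} 124, 2004.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld. \emph{Positivity in algebraic geometry I, II}. Springer, 2004.

\bibitem[Li26]{Li26} M.-L.~Li. Boundedness of Calabi--Yau threefolds I: Reducible cup cubic cases. arXiv:2612.42527.

\bibitem[LT18]{LT18} S.~Lu and B.~Taji. A characterization of finite quotients of abelian varieties. \emph{Int. Math. Res. Not.}, 2018.

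\bibitem[Miy87]{Miy87} Y.~Miyaoka. The Chern classes and Kodaira dimension of a minimal variety. \emph{Adv. Stud. Pure Math.} 10, 1987.

\bibitem[Nak05]{Nak05} M.~Nakamaye. Seshadri constants at very general points. \emph{Trans. Amer. Math. Soc.} 357, 2005.

\bibitem[OAI26a]{OAI26a} OpenAI. Log abundance in characteristic zero. Preprint, github.com/openai/math, 2026.

\bibitem[OAI26b]{OAI26b} OpenAI. Uniform log Iitaka fibrations and bounded moduli denominators. Preprint, github.com/openai/math, 2026.

\bibitem[Ogu93]{Ogu93} K.~Oguiso. On algebraic fiber space structures on a Calabi--Yau 3-fold. \emph{Internat. J. Math.} 4, 1993.

\bibitem[SBW94]{SBW94} N.~Shepherd-Barron and P.~M.~H.~Wilson. Singular threefolds with numerically trivial first and second Chern classes. \emph{J. Algebraic Geom.} 3, 1994.

\bibitem[UI26]{UI26} Uniform indices and effective Iitaka fibrations. Preprint, arXiv:2612.25064.

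\bibitem[Vie95]{Vie95} E.~Viehweg. \emph{Quasi-projective moduli for polarized manifolds}. Springer, 1995.

\bibitem[Wil21]{Wil21} P.~M.~H.~Wilson. Boundedness questions for Calabi--Yau threefolds. \emph{J. Algebraic Geom.} 30, 2021.

\bibitem[Xu26]{Xu26} K.~Xu. Picard ranks and Hodge numbers of Calabi--Yau varieties. arXiv:2611.30618.

\bibitem[Yau78]{Yau78} S.-T.~Yau. On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I. \emph{Comm. Pure Appl. Math.} 31, 1978.

\end{thebibliography}

\end{document}
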